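\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Pic}{\operatorname{Pic}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theom}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[FGA in positive characteristic]
{Asymptotically saturated algebras in positive characteristic}
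\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic $p>0$, we prove Shokurov's FGA conjecture for big
algebras on pairs of any dimension which have a log resolution. We also
show that without bigness the conjecture fails, for every $p$, on a Fano
variety with terminal singularities.
\end{abstract}

\maketitle

\section*{Introduction}

Shokurov conjectured that a bounded algebra on a weak log Fano fibration is
finitely generated as soon as it is {\em asymptotically saturated}, and made
this FGA conjecture the basis of an inductive construction of flips
(\cite{Sh}). He proved it in dimension at most two, and Ambro proved it for
toric algebras (\cite{Am}). In characteristic zero, flips were later obtained
by another route, which rests on vanishing theorems (\cite{HM,BCHM}). In
characteristic $p$, they were constructed for threefolds with $p>3$
(\cite{HX,Bi,HW}). The conjecture was made in characteristic zero, but neither
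its statement nor the convex geometry of \cite{Am} refers to the base field.
We show that in characteristic $p$ it is true for the algebras that flips
require, and false in general.

\begin{theom}\label{main}
Let $\Bbbk$ be an algebraically closed field of characteristic $p>0$.
\begin{itemize}
\item[(1)] Let $\pi\colon X\to S$ be a morphism of projective varieties over
$\Bbbk$, and $B$ an effective $\Q$-divisor such that $(X,B)$ is Kawamata log
terminal and has a log resolution, and $-(K+B)$ is $\pi$-nef. Let
$\cL\subseteq\bigoplus_{i\ge0}\pi_*\cO_X(iD)$ be a graded $\cO_S$-subalgebra,
asymptotically saturated with respect to $(X/S,B)$. If $\cL$ is big, then it is
finitely generated.
\item[(2)] There exist a $\Q$-factorial terminal Fano variety $X$ over $\Bbbk$
and a graded subalgebra $\cL\subseteq\bigoplus_{i\ge0}H^0(X,iD)$ which is
asymptotically saturated with respect to $(X,0)$ and is not finitely generated.
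\end{itemize}
\end{theom}

Here $D$ is a divisor on $X$, and {\em big} means of transcendence degree
$\dim X+1$ over $\Bbbk$. If $\pi$ is birational, every $\cL\ne\cL_0$ is big.
The proof of (1) also gives the following.

\begin{theom}\label{flips}
Let $\pi\colon X\to S$ be a morphism of projective varieties over $\Bbbk$, and
let $(X,B)$ be a Kawamata log terminal pair, with rational boundary, which has
a log resolution. If $K+B$ is $\pi$-big, then
$\bigoplus_i\pi_*\cO_X(\lfloor i(K+B)\rfloor)$ is finitely generated. In
particular, flips of such pairs exist, and smooth projective varieties of
general type have finitely generated canonical rings.
\end{theom}

A normal toric algebra is essentially a convex set, and saturation keeps
lattice points away from the outside of its multiples. In \cite{Am} this forces
the set to be a rational polyhedron, whose facets have log discrepancy at most
one. We show likewise that a big saturated algebra is cut out, up to
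normalization, by rational conditions along divisors of log discrepancy at most
one. This makes it a log canonical algebra. If $\cL$ is not big, saturation
also asks a certain finite dimensional space of functions on the generic fiber
to consist of constants. In characteristic $p$ this can be achieved by dividing
by a finite group, and (2) follows.

The main tool, which replaces vanishing, is the Wronskian. We filter sections
by their multiplicity at a general point, and let the point degenerate. Since
Wronskians take values in powers of the canonical bundle, the valuations which
support the limit filtration have bounded log discrepancy, hence bounded
growth. Comparing this bound with the number of jets gives first a Zariski
decomposition, and then its semiampleness. Several ingredients have known
models. Flat limits of powers of maximal ideals bound local volumes in
\cite{LX}, and convolutions of filtrations are used in \cite{XZ}. Izumi
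inequalities are tied to log discrepancies and volumes in \cite{Li}, and log
discrepancies of arbitrary valuations are treated without resolution in
\cite{Te,Ca}.

Section 1 contains results on semigroups and on nef divisors. In Section 2 we
describe big saturated algebras (Theorem~\ref{structure}). The Wronskian
estimates are proved in Section 3, and applied in Sections 4 and 5 to log
canonical rings. Theorems~\ref{main} and~\ref{flips} are proved in Section 6.
The proof of Theorem~\ref{main}(2) uses only Definition~\ref{sat}.

\section{Preliminary}

We write $A_{X,B}(E)$ for the log discrepancy of a prime divisor $E$ over $X$,
and $q$ for powers of $p$. For a separating transcendence basis $y=(y_i)$ of a
function field, $D^\alpha$ are the Hasse derivatives and
$\omega_y=\bigwedge_i dy_i/y_i$. On any normal model, $\omega_y$ has at most
simple poles. A {\em truncation} is a Veronese subalgebra. Finite generation of
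a graded subalgebra of $\bigoplus\pi_*\cO_X(iD)$ is unaffected by truncation
and by integral closure.

\subsection{Semigroups and convex sets}

For a semigroup $\Gamma\subset\Z_{>0}\times\Z^N$ with levels
$\Gamma_m\subset\Z^N$, let $\square(\Gamma)$ be the closure of
$\bigcup_m\frac1m\Gamma_m$. We call $\Gamma$ {\em full} if it generates
$\Z^{N+1}$ and the convex set $\square(\Gamma)$ is bounded.

\begin{thm}[Khovanskii, see {\cite[\S1]{KK}}]\label{khov}
Let $\Gamma$ be full, and let $\Omega$ be a compact subset of the interior of
$\square(\Gamma)$. Then some finitely generated subsemigroup of $\Gamma$
contains $\{m\}\times(m\Omega\cap\Z^N)$ for all $m\gg0$.
\end{thm}

\begin{lem}\label{uniform}
Let $\Gamma$ be full, and let $\ell_m$ be integers with
$0<\lim\ell_m/m^N<\frac12\vol\square(\Gamma)$. Let $\cG$ be the set of
subsemigroups $\Gamma'$ with $\#(\Gamma_m\setminus\Gamma'_m)=\ell_m$ for all
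$m$. Then each $\Gamma'\in\cG$ is full, and the barycenter of
$\frac1m(\Gamma_m\setminus\Gamma'_m)$ converges as $m\to\infty$, uniformly on
$\cG$.
\end{lem}

\begin{proof}
A proper subgroup of $\Z^{N+1}$ misses infinitely many levels, or has density
at most $\frac12$ in each. So $\Gamma'$ is full, and its barycenters converge
by Theorem~\ref{khov}. Choose a compact convex $\Omega$ in the interior of
$\square(\Gamma')$, with complement of volume less than $\epsilon$. The
$\Gamma''\in\cG$ which contain the finitely many generators given by
Theorem~\ref{khov} form a neighborhood of $\Gamma'$ in the product topology.
Since $\#\Gamma''_m=\#\Gamma'_m$, the sets $\Gamma''_m$ and $\Gamma'_m$ differ
by at most $3\epsilon m^N$ points once $m$ exceeds a bound independent of
$\Gamma''$. As $\cG$ is compact, the convergence is uniform.
\end{proof}

\subsection{Nef divisors}

The first lemma follows the method of \cite{Mu}.

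\begin{lem}\label{frob}
Let $M$ be an effective divisor on a smooth projective variety $V$, let
$z,z'\in V$ and $\eta\ge0$. Suppose that $f_i\in H^0(m_iM)$ satisfy
$\ord_zf_i\ge\eta m_i$ and $\ord_{z'}(f_i)/m_i\to0$. Then
$M\cdot C\ge\eta\mult_zC$ for every curve $C$ through $z'$.
\end{lem}

\begin{proof}
Let $d=\dim V$ and $A=K_V+(d+1)H$, with $H$ very ample. Let ${\rm Fr}$ be the
$q$-th power Frobenius. For $q\gg0$ the sheaf
$$
{\mathcal H}om({\rm Fr}_*\cO_V,\cO_V(A))={\rm Fr}_*\cO_V(K_V+q(d+1)H)
$$
is $0$-regular, hence globally generated. Fix an integer $t>0$, and $i$ with
$\ord_{z'}f_i<m_i/t$. Multiplying $f_i^{\lfloor qt/m_i\rfloor}$ by a bounded
power of the equation of $M$, we obtain for $q\gg0$ a section $g$ of $qtM$ with
$\ord_{z'}g<q$ and $\ord_zg\ge q(\eta t-1)$. In local coordinates,
$g=\sum x^\alpha g_\alpha^q$ with $0\le\alpha_j<q$. The global homomorphisms
send $g$ to sections of $tM+A$ which generate the ideal $(g_\alpha)$. So one of
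these sections is non-zero at $z'$, and all have order at least $\eta t-1-d$ at
$z$. Intersect with $C$ and let $t\to\infty$.
\end{proof}

If $M$ is nef, the {\em $M$-class} of a closed point is the set of closed
points joined to it by connected unions of curves $C$ with $M\cdot C=0$. We
use the following results on projective schemes over $\Bbbk$.
\begin{itemize}
\item[-] A nef line bundle is semiample if it is so on the union of the
subvarieties on which it is not big. Being semiample, or torsion, is invariant
under finite universal homeomorphisms (\cite[0.2, 1.4]{Ke}).
\item[-] If $\Bbbk$ is uncountable, a line bundle which is semiample on the
closed fibers of a projective morphism of schemes of finite type is relatively
semiample (\cite[Theorem 1.2]{CT}). Semiampleness descends along proper
surjections onto normal varieties (\cite[\S2]{CT}).
\item[-] A finite set theoretic equivalence relation has a geometric quotient,
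which is an algebraic space (\cite[Theorem 6]{Ko}).
\end{itemize}
The next statement is a variant of the gluing criterion in \cite{CT}.

\begin{thm}\label{criterion}
Let $\Bbbk$ be uncountable, and let $M$ be a nef Cartier divisor on a
projective variety $W$. Assume that
\begin{itemize}
\item[(i)] every $M$-class is closed, and $M$ is torsion on it;
\item[(ii)] every positive dimensional subvariety on which $M$ is not big is
covered by $M$-trivial curves.
\end{itemize}
Then $M$ is semiample.
\end{thm}

\begin{proof}
Let $T\subseteq W$ be closed and reduced, and suppose $M$ is semiample on all
proper closed subsets of $T$. By Noetherian induction, it suffices to show that
$M|_T$ is semiample. If $T$ is irreducible and $M|_T$ is big, this is Keel's
theorem. We exclude this case.

(1) {\em $M$ is semiample on the normalization $T^\nu$.} We may assume $T$
irreducible. By (ii), there is a flat family of $M$-trivial curves
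${\mathcal C}\to H$ covering $T$, with ${\mathcal C},H$ projective varieties
and $\dim H=\dim T-1$. By (i) and \cite{CT}, a multiple of $M|_{\mathcal C}$
comes from a line bundle on the Stein factorization $H'$. By induction, $M$ is
semiample on a multisection of ${\mathcal C}\to H$. Semiampleness therefore
passes to $H'^\nu$, to ${\mathcal C}^\nu$, and to $T^\nu$.

(2) Let $T'\subsetneq T$ be the non-normal locus, and let
$T^\nu\sqcup T'\to Y$ be the contraction defined by $M$. Each point of $T^\nu$
over $T'$ has two images in $Y$. These pairs, their transposes and the diagonal
form a closed set $\cR_1\subset Y\times Y$. Let $\cR_i$ be its $i$-fold
composite and $\cR=\bigcup\cR_i$. Each class of $\cR$ is finite, since it lies
in the image of an $M$-class. In particular, $\cR_i$ is finite over both
factors.

We claim that $\cR(E)$ is closed for every closed $E\subseteq Y$, and argue by
induction on $e=\dim E$. Choose a very general point on each $e$-dimensional
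component of $E$. Every $e$-dimensional component of $\cR_i(E)$ contains a
point equivalent to one of these and lying on no other component. So the number
of such components is bounded, and for large $i$ we have
$\cR_{i+1}(E)=\cR_i(E)\cup E'$, with $E'$ closed of dimension less than $e$.
Then $\cR(E)=\cR_i(E)\cup\cR(E')$, proving the claim. The same argument applies
to the diagonal in $Y\times Y$, with $\cR$ acting on the second factor. Hence
$\cR$ is closed, and $Y/\cR$ exists.

(3) The image $\tilde T$ of $T^\nu\sqcup T'$ in $T\times Y/\cR$ is finite and
bijective over $T$. By (i) and \cite{CT}, applied \'etale locally on $Y/\cR$, a
multiple of $M|_{\tilde T}$ comes from a line bundle on the Stein factorization
of $\tilde T\to Y/\cR$. The image of $T^\nu$ in $Y$ is a finite cover of this
space, on which the line bundle is ample. So it is ample, and $M|_T$ is
semiample.
\end{proof}

\section{Asymptotic saturation}

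In this section $S$ is affine, $X\to S$ is projective, $(X,B)$ is Kawamata log
terminal and $A=A_{X,B}$. We consider a graded $\cO(S)$-algebra
$\cL=\bigoplus\cL_iu^i\subset\Bbbk(X)[u]$ with $\cL_i\subseteq H^0(X,iD)$. We
may take $D$ Cartier. Let $\bar\cL$ be the integral closure of $\cL$ in
$\Bbbk(X)[u]$, and set $h_i(E)=\min_{f\in\cL_i}\ord_Ef$.

\begin{defn}[\cite{Sh}]\label{sat}
$\cL$ is {\em asymptotically saturated} if there is $I>0$ with the following
property, for all positive multiples $i,j$ of $I$. If $f\in\Bbbk(X)^*$ satisfies
$$
\ord_Ef>\tfrac jih_i(E)-A(E)
$$
for all prime divisors $E$ over $X$, then $\ord_Ef\ge h_j(E)$ for all $E$.
\end{defn}

The conclusion implies $f\in\bar\cL_j$. Suppose that $(X,B)$ has a log
resolution $\mu\colon Y\to X$. Write $\mu^*(K+B)=K_Y+B_Y$, with positive and
negative parts $B_Y=B^+-B^-$. After blowing up strata, the components of $B^+$
are disjoint (\cite[2.36]{KM}).

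\begin{thm}[Big saturated algebras]\label{structure}
If $\cL$ is big and asymptotically saturated, there is a $\Q$-divisor $D_0$ on
$Y$ such that a truncation of $\bar\cL$ is isomorphic to
$\bigoplus_jH^0(Y,j(D_0+tB^-))$, for every $t\ge0$.
\end{thm}

\begin{proof}
Call a finite set $\Theta\subset\Bbbk(X)^*$ {\em $N$-small} if
$\min_{\theta\in\Theta}\ord_E\theta<NA(E)$ for all $E$. Since $B_Y$ has simple
normal crossings and coefficients less than one, any single function is
$N$-small for large $N$. After a truncation, for $j\ge1$ we have
\begin{equation}\label{S}
\Theta\mbox{ is $N$-small},\quad f^N\Theta\subset\bar\cL_{Nj}
\quad\Longrightarrow\quad f\in\bar\cL_j.
\end{equation}
Indeed, for sufficiently divisible $i$ we have
$\ord_E(f^N\theta)\ge\frac{Nj}ih_i(E)$ for all $E$ and all $\theta\in\Theta$, so
Definition~\ref{sat} applies to $f$.

(1) As $\cL$ is big, every rational function is a quotient of two elements of
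$\bar\cL$ of the same degree. Take an affine open subset of $Y$ disjoint from
$B_Y$ and $\mu^*D$, and a common denominator for generators of its ring. We
truncate, and divide by powers of this denominator. After shrinking the open
set to an affine $U$, we may thus assume $1\in\bar\cL_1$ and
$\bigcup_j\bar\cL_j=\cO(U)$.

For $f\in\cO(U)$, set $\deg f=\inf\{j/i;\ f^i\in\bar\cL_j\}$. Note that
$\deg f<j$ implies $f\in\bar\cL_j$. The semivaluations
$v\colon\cO(U)\to\R\cup\{\infty\}$ with $v\ge-\deg$ form a compact space, and
$\deg f=\max_v(-v(f))$ for $f\ne0$ (\cite[1.2.1, 1.3.1]{Be}). By Zorn's lemma,
there is a minimal closed subset $\cW$ on which this maximum is attained
whenever $\deg f>0$. For $j\ge1$ we have
\begin{equation}\label{cut}
\bar\cL_j=\{f\in\cO(U);\ v(f)\ge-j\mbox{ for all }v\in\cW\}.
\end{equation}
Indeed, if $\deg f\le j$ then $f^{N-1}\in\bar\cL_{Nj}$ for all $N$, and
\eqref{S} applies with $\Theta=\{1/f\}$.

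(2) Fix $v\in\cW$. By minimality, for each neighborhood of $v$ there is $s$
with $\deg s>0$ whose maximum on $\cW$ is attained only in this neighborhood.
Hence, given finitely many $\phi\in\cO(U)$, we can choose $s$ so that for all
$i\gg0$ the number $\deg(s^i\phi)-i\deg s$ lies in a prescribed neighborhood of
$-v(\phi)\in[-\infty,\infty)$.

Suppose $v(\theta)=\infty$ for some $\theta\ne0$, and let $\theta$ be
$N$-small. A high power $f$ of a suitable $s$ has
$\deg(f^N\theta)<N(\deg f-1)$. This contradicts \eqref{S} for
$j=\lceil\deg f\rceil-1$. So $v$ is a valuation of $\Bbbk(X)$.

(3) {\em If $\Theta$ is $N$-small and $0<\gamma\in v(\Bbbk(X)^*)+\Z$, then
$\min_\Theta v\le N\gamma$.}

Otherwise $\min_\Theta v>N(\gamma+3\eta)$ for some $\eta>0$. Let
$\gamma\equiv v(g)\bmod\Z$. Choose $c\ne0$ such that $\phi_l=cg^l$ and
$\phi_l^N\Theta$ lie in $\cO(U)$ for $0\le l\le\lceil1/\gamma\rceil$. Choose $s$
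as in (2) for these functions, with error less than $\eta$. For large $i$ there
are $l$ and an integer $j\ge1$ with
$$
j+\eta<i\deg s-v(\phi_l)\le j+\eta+\gamma.
$$
Then $f=s^i\phi_l$ has $\deg f>j$, while $\deg(f^N\theta)<Nj$ for all
$\theta\in\Theta$. This contradicts \eqref{S}.

(4) Suppose $v$ is non-trivial. It is nonnegative on $\cO(S)$, so it has a
center $Z\subset Y$, of codimension $c\ge1$. Choose \'etale coordinates
$x_1,\dots,x_n$ at the generic point of $Z$, such that $x_1,\dots,x_c$ define
$Z$ and include equations of the components of $B_Y$ through $Z$. Let $a_i$ be
the log discrepancy of $(x_i=0)$ for $i\le c$, and $a_i=1$ for $i>c$. The
support of $B_Y+\sum a_i\dv(x_i)+\dv(\omega_x)$ does not contain $Z$, so this
divisor is at most some effective very ample $H\not\supset Z$. Since $\omega_x$
has simple poles, for every $E$ we have
$$
\textstyle\sum_ia_i\ord_Ex_i\le A(E)+\ord_EH.
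$$
Hence the functions $(g\prod x_i^{a_i})^{N-1}$, with $g$ in a finite set of
sections generating $\cO_Y(H)$, form an $N$-small set whenever $N-1$ is
sufficiently divisible. Letting $N\to\infty$ in (3), we obtain
$$
\textstyle\sum_{i\le c}a_iv(x_i)\le\gamma\quad
\mbox{for all }0<\gamma\in v(\Bbbk(X)^*)+\Z.
$$
At most one $a_i$ is less than one. Taking $\gamma=v(x_i)$, we find $c=1$ and
$a_1\le1$. Thus $v=d^{-1}\ord_Z$, where $Z$ is a prime divisor not contained in
$B^-$. The same inequality shows that $d$ is rational, with denominator at most
$1/a_1$.

(5) Let $Z$ be a prime divisor in $Y\setminus U$. If $Z$ occurs in (4), we take
as its coefficient in $D_0$ the least $d$ that occurs. Otherwise we take any
number at least $\mult_Z\mu^*D$. By \eqref{cut}, $\bar\cL_j=H^0(Y,jD_0)$ for
every such choice. The components of $B^-$ are of the second kind.
\end{proof}

\section{Wronskian estimates}

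Sections 3--5 are devoted to the following statement.

\begin{thm}\label{adjoint}
Let $X$ be a smooth projective variety of dimension $n\ge1$, and let
$0<\epsilon_0\le\frac12$. Let $\Delta=\Delta'+\Delta''$ be a sum of effective
$\Q$-divisors, where $\Delta'$ has simple normal crossings and coefficients at
most $1-2\epsilon_0$, and $\mult_x\Delta''\le\epsilon_0/pn$ for all $x$. If
$K+\Delta$ is big, its section ring is finitely generated.
\end{thm}

We may assume that $\Bbbk$ is uncountable. Fix $D\in|r(K+\Delta)|$ which is at
least some effective very ample divisor. Then $H^0(D)\subset\Bbbk(X)$ contains
$1$, and local coordinates $y_1,\dots,y_n$ at some point. Set $y_0=u$, $N=n+1$
and
$$
R_j=H^0(jD)u^j,\qquad R_{[i,j]}=R_i\oplus\dots\oplus R_j,\qquad Q_m=R_{[m,2m]}.
$$
We have $\dim R_j\ge j^n/n!$. Let $\rho\colon P=P(X,D)\to X$ be the
$\PP^1$-bundle with function field $\Bbbk(X)(u)$ and with disjoint sections
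$P_0,P_\infty$ such that $\dv(u)=\rho^*D+P_0-P_\infty$. Then
$$
R_{[i,j]}=H^0(P,jP_\infty-iP_0),\qquad K_P=\rho^*K_X-P_0-P_\infty.
$$

Let $\cM$ be a line bundle on $P$, and set $l=\binom{k+N}N$ and
$c_k=\binom{k+N}{N+1}$. The determinant of the principal parts of order $k$ of
sections $f_1,\dots,f_l$ of $\cM$ is their {\em Wronskian}
$$
W_k(f_1,\dots,f_l)\in H^0(\cM^l\otimes\omega_P^{c_k}).
$$
In any separating basis $x$, it equals
$\det(x^\alpha D^\alpha f_i)_{|\alpha|\le k}\,\omega_x^{c_k}$. Multiplying all
$f_i$ by $g$ multiplies it by $g^l$. If $W_1(f_0,\dots,f_N)\ne0$, the Wronskian
of the monomials of degree $k$ in $f_0,\dots,f_N$ is
$\pm W_1(f_0,\dots,f_N)^{c_k}$, as one sees by taking $x_i=f_i/f_0$.

\begin{defn}
A {\em filtration} assigns to each section $f$ of each line bundle on $P$ a
number $F(f)\in[0,\infty]$, invariant under isomorphisms, such that
$F(0)=\infty$ and
$$
F(f+g)\ge\min(F(f),F(g)),\qquad F(fg)\ge F(f)+F(g).
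$$
It is {\em additive} if the last inequality is always an equality, and a
{\em valuation} if moreover $F(f)<\infty$ for $f\ne0$. It is {\em $a$-tame} if
for all $k$
\begin{equation}\label{tame}
\textstyle F(W_k(f_1,\dots,f_l))\ge\sum_iF(f_i)-ac_k.
\end{equation}
We set $\hat F(f)=\lim_jF(f^j)/j$, and $F^kU=\{f\in U;\ F(f)\ge k\}$ for a space
of sections $U$. The value of $F$ on an effective divisor is its value on an
equation.
\end{defn}

\begin{exmp}\label{limit}
Let $\cO\supset\Bbbk$ be a valuation ring of $\Bbbk(P)$ with residue field
$\Bbbk$. The base change of $P$ to $\Bbbk(P)$ has a tautological rational point.
Let $F_\cO(f)$ be the largest multiplicity at this point of a lift of
$f\in H^0(\cM)$ to $\cO\otimes_\Bbbk H^0(\cM)$. This {\em limit filtration} is
$N$-tame, because $D^\alpha$ lowers multiplicities by at most $|\alpha|$ and
$\sum_{|\alpha|\le k}|\alpha|=Nc_k$. Since submodules of $\Bbbk(P)^\ell$ of
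finite type over $\cO$ are free, we have
\begin{equation}\label{vol}
\textstyle\dim H^0(\cM)/F^k_\cO H^0(\cM)\le\binom{k+n}N.
\end{equation}
\end{exmp}

\begin{exmp}
The {\em convolution} $(F*F')(f)$ is the maximum of $\min_i(F(f_i)+F'(f_i))$
over all decompositions $f=\sum f_i$. It is a filtration, at least $F+F'$. If
$F$ is $a$-tame and $F'$ is $a'$-tame, then $F*F'$ is $(a+a')$-tame, since $W_k$
is multilinear.
\end{exmp}

\begin{lem}\label{growth}
Let $w$ be an additive filtration which is finite on some ample effective
divisor and satisfies \eqref{tame} for $k=1$.
\begin{itemize}
\item[(i)] $w$ is an $a$-tame valuation.
\item[(ii)] Suppose $a\le2N+1$, and $w(h)\le i_0$ for some
$h\in R_{[i_0,j_0]}$ with $i_0\ge1$. Then $w\le C_0j$ on
$R_{[i,j]}\setminus0$ for all $0\le i\le j$, where $C_0\ge1$ is independent of
$w$.
\end{itemize}
\end{lem}

\begin{proof}
On the section ring of the ample divisor, $w$ defines a point of the scheme $P$
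and a valuation of its residue field. Let $z$ be a closed point in the closure
of the center. We obtain a semivaluation $v\ge0$ on $\cO_{P,z}$ and a
homomorphism $\xi\colon\Pic P\to\R$ such that $w(f)=v(f)+\xi(\cM)$ for
$f\in H^0(\cM)$, where $v(f)$ is the value of a local equation. Choose
coordinates $x_1,\dots,x_N$ at $z$ such that $x_1,\dots,x_n$ come from $X$ and
are adapted to $\Delta'$, and $x_N$ defines $P_0+P_\infty$ if this divisor
contains $z$. With $b=a+\xi(K_P)$, the hypothesis reads
\begin{equation}\label{jac}
\textstyle v(\det(\partial g_i/\partial x_j))\ge\sum_iv(g_i)-b.
\end{equation}
Hence $\sum v(x_i)\le b$ and
$v(\partial g/\partial x_j)\ge v(g)+\sum_{i\ne j}v(x_i)-b$.

(i) Let $0\ne g\in\cO_{P,z}$, and write $g=\sum x^\alpha g_\alpha^p$ with
$0\le\alpha_i<p$. Each $g_\alpha^p$ is an $\cO_{P,z}$-linear combination of
ordinary derivatives of $g$ of order at most $N(p-1)$. So
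$v(g)+Nb\le p(v(g_\alpha)+Nb)$. Some $g_\alpha$ has order at most
$\ord_z(g)/p$ at $z$. Iterating until we reach a unit, we get
\begin{equation}\label{izumi}
v(g)\le pNb\ord_zg.
\end{equation}
Thus $w$ is a valuation. Extend it to rational sections. The hypothesis says
that $w(\omega_t)\ge-a$ for every separating basis $t$ of $\Bbbk(P)$. Choose $t$
with $w(\omega_t)$ within $\eta$ of the infimum. Replacing $t_i$ by $g$ shows
that $t_i\partial/\partial t_i$ lowers $v$ by at most $\eta$. The projections of
$\Bbbk(P)$ onto the summands $t^\alpha\Bbbk(P)^p$ are polynomials of degree
$N(p-1)$ in these operators. By iteration, the projections onto the summands
$t^\alpha\Bbbk(P)^q$ lower $v$ by at most $Nq\eta$. For $|\beta|<q$, the
operator $t^\beta D^\beta$ acts on each of these summands by a scalar, so it
obeys the same bound. Fixing $q>k$ and letting $\eta\to0$ gives \eqref{tame}.

(ii) Let $b'=b-v(P_0+P_\infty)$. Then $\sum_{i\le n}v(x_i)\le b'$, and the
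proof of \eqref{izumi} gives $v(g)\le pnb'\ord_zg$ for functions $g$ from $X$.
So $v(\rho^*\Delta)\le(1-\epsilon_0)b'$. Let $\kappa=\xi(\rho^*D)/r$. As
$w\ge0$, we have $\xi(\rho^*K_X)\le\kappa+v(\rho^*\Delta)$. The formula for
$K_P$ now gives
$$
\epsilon_0b'+w(P_0)+w(P_\infty)\le a+\kappa.
$$
One of $P_0,P_\infty$, say $P'$, misses $z$. Then $\xi(P')=w(P')\ge0$. Since
$j_0P_\infty-i_0P_0\sim i'\rho^*D+(j_0-i_0)P'$ with $i'\in\{i_0,j_0\}$, we get
$i'r\kappa\le w(h)\le i_0$, so $\kappa\le1$. The three terms on the left above
are nonnegative. Hence they are bounded, and so are $|\kappa|$ and $\xi(P')$.
From $P_\infty-P_0\sim\rho^*D$ we see that $|\xi(P_0)|$ and $|\xi(P_\infty)|$
are bounded, and therefore also $v(P_0+P_\infty)$ and $b$. Non-zero elements of
$R_{[i,j]}$ have multiplicities $O(j)$ on $P$, so \eqref{izumi} completes the
proof.
\end{proof}

\begin{lem}\label{support}
Let $F$ be $a$-tame, and let $h$ be a section which vanishes along
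$\rho^*D+P_\infty$, with $\hat F(h)<\infty$. Then there is an $a$-tame
valuation $w\ge F$ with $w(h)=\hat F(h)$.
\end{lem}

\begin{proof}
By the binomial formula, $\hat F$ is a filtration. Apply \eqref{tame} to the
monomials of degree $k$ in $f_0,\dots,f_N$. Each $f_i$ occurs in them with total
exponent $c_k$, and $l/c_k\to0$. Dividing by $c_k$ and letting $k\to\infty$, we
see that $\hat F$ satisfies \eqref{tame} for $k=1$.

We now use the localization argument of \cite[\S1.2]{Be}. By Zorn's lemma,
there is a maximal filtration $w\ge\hat F$ such that $w=\hat w$,
$w(h)=\hat F(h)$, and \eqref{tame} holds for $k=1$. If $w(g)<\infty$, set
$$
w_g(f)=\lim_j\,(w(fg^j)-jw(g)).
$$
Then $w_g\ge w$ is a filtration with $w_g=\hat w_g$, which satisfies
\eqref{tame} for $k=1$. Since $w_h(h)=w(h)$, maximality gives $w_h=w$, that is
$w(fh)=w(f)+w(h)$ for all $f$. Then $w_g(h)=w(h)$ for every $g$, so $w_g=w$.
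Thus $w$ is additive. The support of $\rho^*D+P_\infty$ contains an ample
effective divisor, so Lemma~\ref{growth}(i) applies.
\end{proof}

\section{Zariski decomposition}

For $v=\ord_E$, with $E$ a prime divisor over $X$, set
$$
h(v)=\lim_{j\to\infty}\tfrac1j\min\{v(\phi);\ \phi\in H^0(jD)\}.
$$
In the toric case, this is the support function of \cite{Am}.

\begin{thm}\label{descent}
There exist a normal projective birational model $Y$ of $X$ and a $\Q$-Cartier
$\Q$-divisor $D_Y$ such that $h(v)=-v(D_Y)$ for all $v$. In particular,
$H^0(X,jD)=H^0(Y,jD_Y)$ for all $j\ge0$.
\end{thm}

For $f=\phi u^j$, let $\nu(f)\in\Z^N$ consist of $j$ and the lexicographically
least exponent of $\phi$ in the coordinates $y_1,\dots,y_n$. For an integer
$T\ge2$, the values of $\nu$ on homogeneous elements of $R_{[m,Tm]}$ are the
levels of a full semigroup $\Gamma$. A graded subspace takes as many values as
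its dimension. A limit filtration $F$ is {\em graded} if the spaces
$F^kR_{[i,j]}$ are graded. Given $\lambda>0$, the spaces
$F^{\lambda m}R_{[m,Tm]}$ then define a subsemigroup $\Gamma'$, as in \cite{BC}.
Set $\delta=\frac1{10}$.

\begin{lem}\label{middle}
The following holds for all sufficiently small $\lambda>0$. For every graded
limit filtration $F$ and every $T\ge2$, the part of
$R_{[m,Tm]}/F^{\lambda m}$ in degrees between $(1+\delta)m$ and $(T-\delta)m$
has dimension $o(m^N)$.
\end{lem}

\begin{proof}
By \eqref{vol}, $\Gamma'$ has lower density greater than $\frac12$ in $\Gamma$
for small $\lambda$, so it is full. By Theorem~\ref{khov}, it suffices to show
that $\nu(f)/m\in\square(\Gamma')$ for all $0\ne f\in R_j$ with
$(1+\delta)m\le j\le(T-\delta)m$.

Suppose not. For large $i$ the point $\nu(f^iu)/(im+1)$ is also outside
$\square(\Gamma')$, so $\hat F(f^iu)\le\lambda(im+1)$. Here $f\in R_{[m,Tm]}$
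and $u\in R_{[1,T]}$. Lemma~\ref{support} gives an $N$-tame valuation $w\ge F$
with $w(f)\le2\lambda m$. If $f'$ denotes $f$ viewed in $R_{[j,j]}$, this says
$$
w(f')+(j-m)w(P_0)+(Tm-j)w(P_\infty)\le2\lambda m.
$$
Hence $w(f')\le2\lambda j$ and $w(P_0),w(P_\infty)\le2\lambda/\delta$, and
Lemma~\ref{growth}(ii) applies.

Let $m'$ be large. Write each $i\in[m',2m']$ as $i=bj+i'$ with
$\lambda m'\le i'<\lambda m'+j$. On the non-zero elements of
$f'^bR_{i'}\subset R_i\subset Q_{m'}$ we have $F\le w<C'\lambda m'$, where
$C'=5+C_0+2/\delta$. Since $F$ is graded, the direct sum of these subspaces
injects into $Q_{m'}/F^{C'\lambda m'}$. Letting $m'\to\infty$ in \eqref{vol}, we
get $\lambda^n/n!\le(C'\lambda)^{n+1}/(n+1)!$. This is false for small
$\lambda$.
\end{proof}

\begin{proof}(of Theorem~\ref{descent})
Fix $\lambda<\delta$ as in Lemma~\ref{middle}. Set $k=\lceil\lambda m\rceil$,
$\ell=\binom{k+n}N$ and
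$$
J(f)=(y^\alpha D^\alpha f)_{|\alpha|<k}\in\Bbbk(P)^\ell,
\qquad y=(y_0,\dots,y_n).
$$
For irrational $\vartheta$, extend $v$ to $\Bbbk(P)$ by
$v_\vartheta(\sum\phi_ju^j)=\min(v(\phi_j)+j\vartheta)$. It has the same residue
field as $v$. Composing with a valuation of this residue field, we obtain a
valuation ring $(\cO,{\mathfrak m})$ with residue field $\Bbbk$. It is invariant
under rescaling $u$, so $F=F_\cO$ is graded. Let $\Lambda_{[i,j]}$ be the
$\cO$-span of $J(R_{[i,j]})$. By definition,
$$
R_{[i,j]}/F^k=\Lambda_{[i,j]}/{\mathfrak m}\Lambda_{[i,j]}.
$$

{\em Step 1}: There is a constant $c$, depending on $v$ and $\vartheta$, such
that
\begin{itemize}
\item[(a)] the entries of $J(R_j)$ have $v_\vartheta\ge j(h(v)+\vartheta)-cm$;
\item[(b)] $\Lambda_{[m,m+k-1]}$ contains all vectors with entries of value at
least $cm$.
\end{itemize}
For (a) we need $v(D^\alpha\phi)\ge v(\phi)-c'|\alpha|$ on $\Bbbk(X)$. This holds
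with $c'=1$ for \'etale coordinates $x$ at the generic point of $E=(x_1=0)$.
Taylor expansions in $y$ are obtained from those in $x$ by substituting the
inverse of the series $y(x+t)-y$. This inverse converges on a small $v$-adic
polydisc, which gives the estimate. For (b), note that
$u^my^\beta\in R_{[m,m+k-1]}$ for $|\beta|<k$. The vectors
$J(u^my^\beta)/u^my^\beta$ are constant, and independent by the Leibniz rule.

In particular, $\dim Q_m/F^k=\ell$. Let $m\,e_m(\vartheta)$ be the average
degree of this graded space. By Lemma~\ref{uniform}, $e_m(\vartheta)$ tends to a
limit $e(\vartheta)$, {\em uniformly in $v$ and $\vartheta$}.

If $f_1,\dots,f_\ell\in Q_m$ are homogeneous of total degree $d$, then
$\det J(f_i)=\phi u^d$ with $\phi\in\Bbbk(X)$. These $\phi$ span a finite
dimensional space independent of $v$. Let $\gamma_d(v)$ be the minimum of $v$ on
it. A generator of $\det\Lambda_{[m,2m]}$ has value
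$$
\Phi(\vartheta)=\min_d\,(\gamma_d(v)+d\vartheta),
$$
and the minimum is attained only at $d=\ell m\,e_m(\vartheta)$.

{\em Step 2}: If $\vartheta>-h(v)$, then $e(\vartheta)\le1+\delta$.

By (a) and (b), for large $T$ the space $R_{[m,Tm]}/F^k$ is zero in degrees at
least $(T-\delta)m$. It has dimension $\ell$. By Lemma~\ref{middle}, its part of
degree at most $(1+\delta)m$ has dimension $\ell-o(\ell)$. This part is a
quotient of the corresponding part of $Q_m/F^k$.

{\em Step 3}: If $\vartheta<-h(v)$, then $e(\vartheta)\ge2-\delta$.

Let $10\mid m$, and take an irrational $\vartheta'>-h(v)$. By Step 2, the module
$\Lambda_{[m,2m]}$ for $\vartheta'$ has a basis with all but $o(\ell)$ members
in $\Lambda_{[m,(1+\delta)m]}$. By (a) and (b), the others fall into this
submodule after multiplication by a scalar of value $O(m)$. So there are
homogeneous $g_1,\dots,g_\ell\in R_{[m,(1+\delta)m]}$ with
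$v_{\vartheta'}(\det J(g_i))\le\Phi(\vartheta')+o(\ell m)$. Choose
$s\in R_{(1-\delta)m}$ with $v_{\vartheta'}(s)\le m(h(v)+\vartheta')+o(m)$. The
$sg_i$ lie in $Q_m$ and have degree at least $(2-\delta)m$, and
$\det J(sg_i)=s^\ell\det J(g_i)$. Therefore
$$
\Phi(\vartheta)\le\Phi(\vartheta')+\ell m\bigl(h(v)+\vartheta'
-(2-\delta)(\vartheta'-\vartheta)+o(1)\bigr).
$$
On the other hand,
$\Phi(\vartheta')\le\Phi(\vartheta)+\ell m\,e_m(\vartheta)(\vartheta'-\vartheta)$.
Hence
$$
e(\vartheta)\ge2-\delta-\frac{h(v)+\vartheta'}{\vartheta'-\vartheta},
$$
and we let $\vartheta'$ tend to $-h(v)$.

{\em Step 4}: By uniformity, we can fix one $m$ with
$|e_m(\vartheta)-e(\vartheta)|<\frac14$ for all $v$ and $\vartheta$. Set
$d_0=\frac32\ell m$. The minimum defining $\Phi(\vartheta)$ is attained at some
$d>d_0$ if $\vartheta<-h(v)$, and at some $d<d_0$ if $\vartheta>-h(v)$. So, for
every $v$,
$$
-h(v)=\max_{d>d_0}\ \min_{d'\le d_0}\ \frac{\gamma_{d'}(v)-\gamma_d(v)}{d-d'},
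$$
where only degrees of non-zero determinants are considered. The functions of
$v$ given by $\Q$-Cartier divisors on models of $X$ are closed under rational
linear combinations. They are also closed under $\min$ and $\max$, as one sees
by blowing up fractional ideals. This gives $Y$ and $D_Y$. The last assertion
holds since $h(\ord_E)\ge-\mult_ED$ for $E\subset X$.
\end{proof}

\section{Semiampleness}

Replacing $r$ and $D$ by a multiple, we may assume that $D_Y$ is Cartier. Let
$W\to Y$ be a smooth projective alteration (\cite{dJ}), and let $M$ be the
pullback of $D_Y$. Let $V=P(W,M)$, with sections $V_0,V_\infty$, and let
$L=2V_\infty-V_0$. Then $Q_m\subseteq H^0(V,mL)$. By Theorem~\ref{descent}, at
every $z\in V$ we have
\begin{equation}\label{free}
\min\{\ord_zf;\ f\in Q_m\}=o(m).
\end{equation}
So $L$ is nef, by Lemma~\ref{frob}.

For a closed point $z\in V$, choose a valuation ring of $\Bbbk(V)$ centered at
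$z$, with residue field $\Bbbk$. Let $F_z$ be the limit filtration of its
restriction to $\Bbbk(P)$. Multiplicities do not drop under pullback or
specialization, so $F_z\le\ord_z$ on each $Q_m$.

Moreover, $\ord_z$ agrees on all $Q_m$ with a tame valuation. Indeed, let $v_0$
be its restriction to $\Bbbk(P)$, a divisorial valuation. The infimum of $v_0$
over the effective $\Q$-divisors in a class is a sublinear function on the
effective cone of $\Pic(P)_\Q$. The big class $2P_\infty-P_0$ is an interior
point of this cone, so by the Hahn--Banach theorem the function has a
supporting linear form $-\xi$ there. Then $v_0+\xi\ge0$, and $v_0+\xi=\ord_z$ on
$Q_m$ by \eqref{free}. It satisfies \eqref{tame} for $k=1$ and some $a$, because
the forms $\omega_t$ have simple poles. So Lemma~\ref{growth}(i) applies.

Fix $z$, and let $F=F_z$. For $\epsilon>0$, let $Z_\epsilon$ be the set of
closed points $z'$ for which there is $\eta>0$ such that, for all $m$,
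$$
f\in F^{\epsilon m}Q_m\quad\Longrightarrow\quad\ord_{z'}f\ge\eta m.
$$
Note that $z\in Z_\epsilon$.

\begin{lem}\label{compare}
There is a constant $C_1$ such that $F(f)\le C_1(\ord_{z'}f+\epsilon m)$ for all
$\epsilon\le\frac12$, $z'\in Z_\epsilon$ and $0\ne f\in Q_m$.
\end{lem}

\begin{proof}
Let $v$ be a tame valuation which agrees with $\ord_{z'}$, and choose
$\tau\in(0,1]$ such that $\tau v$ is $1$-tame. Set $\lambda=2v(f)/m+4\epsilon$,
and fix an integer $t$ with $\lambda/t<\min(\epsilon,\tau\eta)$.

(1) By \eqref{free}, for large $i$ and $d=tim$ there is $g\in uQ_{d-1}$ with
$v(g)\le\epsilon im$. On each $Q_j$ we have $F_{z'}*\tau v\le2v$. Applying
Lemma~\ref{support} to $f^ig$, we get an $(N+1)$-tame valuation
$w'\ge F_{z'}+\tau v$ with $iw'(f)+w'(g)\le\lambda im$. Thus
$$
w'(f)\le\lambda m,\qquad w'(g)<\min(\epsilon,\tau\eta)\,d.
$$

(2) Any decomposition of $g^j$ has a summand $g'$ with $w'(g')\le jw'(g)$. Then
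$v(g')<\eta jd$, so $F(g')<\epsilon jd$. Hence
$\widehat{F*w'}(g)\le2\epsilon d$. By Lemmas~\ref{support} and~\ref{growth},
there is a valuation $w\ge F+w'$ with $w(g)\le2\epsilon d$ and with $w\le2C_0j$
on $Q_j\setminus0$. If $\lambda\ge1$, then $F(f)\le2C_0\lambda m$ and we are
done.

(3) Let $\lambda<1$ and $j\gg0$. Write $j=bd+j'$, with $j'$ within $d$ of
$\lambda j/6C_0$. Then $w<\lambda j$ on $g^bQ_{j'}\setminus0$. So
$w^{\lambda j}Q_j$ has codimension at least $c(\lambda j)^N$, where $c>0$
depends only on $C_0$ and $n$.

Let $\sigma(j)=\dim Q_j/w'^{\lambda j}$. Suppose $j\ge im$ and
$iF(f)\ge\lambda j$. Then $w^{\lambda j}Q_j$ contains
$f^iQ_{j-im}+w'^{\lambda j}Q_j$. As $w'$ is additive and $w'(f)\le\lambda m$,
the image of $f^iQ_{j-im}$ in $Q_j/w'^{\lambda j}$ has dimension at least
$\sigma(j-im)$. Hence
$$
\sigma(j)-\sigma(j-im)\ge c(\lambda j)^N.
$$
Let $e=\lfloor F(f)/\lambda m\rfloor$, and sum over $j=im,2im,\dots,eim$, with
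$i\to\infty$. We get $\sigma(eim)\ge\frac{ce}{N+1}(\lambda eim)^N$. Since
$w'\ge F_{z'}$, \eqref{vol} gives $e\le(N+1)/c$.
\end{proof}

\begin{lem}\label{classes}
The $L$-class of $z$ is closed. If $T\ni z$ is a positive dimensional subvariety
and $L|_T$ is not big, then $T$ contains an $L$-trivial curve through $z$.
\end{lem}

\begin{proof}
For each $\epsilon$, the points $z'$ which satisfy the inequality of
Lemma~\ref{compare} for all $f$ form a closed set. These sets shrink as
$\epsilon\to0$, so they are equal to a fixed closed set $Z$ for small
$\epsilon$. Fix such an $\epsilon$. Then $Z_\epsilon\subseteq Z$, and
$F\le C_1\ord_{z'}$ on $Q_m$ for all $z'\in Z$.

Suppose that a curve $C\subseteq Z$ has $L\cdot C>0$. The divisor $L$ is the
pullback of a nef and big divisor $L'$ on $P(Y,D_Y)$, and $Q_m=H^0(mL')$. By
Fujita's vanishing theorem, there is an ample $H$ such that for all $m\ge0$,
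sections of $mL'+H$ on the image of $C$ extend to $P(Y,D_Y)$. Multiply the
extensions by a fixed non-zero section of some $m_0L'-H$. We obtain subspaces
of $Q_{m+m_0}$ of unbounded dimension, whose non-zero elements all have the same
order along $C$, independent of $m$. So $F$ is uniformly bounded on them, which
contradicts \eqref{vol}. Thus $L|_Z\equiv0$.

By Lemma~\ref{frob}, if $z'\in Z_\epsilon$ with constant $\eta$, then
$L\cdot C\ge\eta\mult_{z'}C$ for every curve $C\not\subseteq Z_\epsilon$. So an
$L$-trivial curve which meets $Z_\epsilon$ lies in it, and the class of $z$ is a
connected component of $Z$. Finally, if $T$ contains no $L$-trivial curve
through $z$, then no curve of $T$ through $z$ lies in $Z_\epsilon$. The Seshadri
constant of $L|_T$ at $z$ is then positive, and $L|_T$ is big.
\end{proof}

\begin{proof}(of Theorem~\ref{adjoint})
It suffices to show that $D_Y$, or equivalently $M$, is semiample. We check the
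hypotheses of Theorem~\ref{criterion}. We have $L|_{V_0}\sim M$, so $M$ is nef.
Since $L\sim\rho^*M+V_\infty\sim2\rho^*M+V_0$, an $L$-trivial curve lies in
$V_0$, in $V_\infty$, or in their complement $V^\circ$. Therefore
Lemma~\ref{classes}, applied to points of $V_0$, gives (ii) and shows that
$M$-classes are closed.

Let $Z$ be an $M$-class, and let $\tilde Z\subset V^\circ$ be the $L$-class of a
point of $V^\circ$ over $Z$. It is closed in $V$, hence finite over $Z$. On the
preimage of an $M$-trivial curve, $L$ is not big. By Lemma~\ref{classes}, each
point of $V^\circ$ in this surface lies on an $L$-trivial multisection. So
$\tilde Z\to Z$ is onto. The group ${\mathbb G}_m$ acts on $V^\circ$ and
permutes the classes. Hence the fibers of $\tilde Z\to Z$ are orbits of the
stabilizer of $\tilde Z$ in $\Bbbk^*$, a group of finite order $t$. The image of
$\tilde Z$ in the torsor of $tM$ is then finite and bijective over $Z$, and $tM$
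is trivial on it. So $M|_Z$ is torsion.
\end{proof}

\section{FGA algebras in positive characteristic}

\begin{proof}(of Theorem~\ref{main}(1) and Theorem~\ref{flips})
It suffices to prove finite generation over the complement $S^\circ$ of a
hyperplane section of $S$. Let $\mu\colon Y\to X$ be a log resolution as in
Section 2, and let $H$ be the pullback of the hyperplane section to $Y$.

For Theorem~\ref{main}(1), let $D_0$ be given by Theorem~\ref{structure} over
$S^\circ$. Adding a multiple of $H$ to its closure, we may assume that $D_0$ is
big on $Y$. Write $D_0\sim_\Q A+E$, with $A$ ample and $E\ge0$. For rational
$\epsilon>0$ we have
$$
\epsilon D_0+B^-+tH\sim_\Q
K_Y+B^++\epsilon E+\bigl(\epsilon A-\mu^*(K+B)+tH\bigr).
$$
The last term is ample for $t\gg0$. We replace it by a general effective
$\Q$-divisor $A'$ with coefficients at most $\frac12$. For small $\epsilon$,
Theorem~\ref{adjoint} applies with $\Delta'=B^++A'$ and $\Delta''=\epsilon E$.
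So the algebra of $D_0+\epsilon^{-1}B^-$ over $S^\circ$ is finitely generated,
and hence so is $\cL$.

For Theorem~\ref{flips}, write $K_Y+B^++tH\sim_\Q A+E$ for large $t$. We argue
in the same way with
$$
(1+\epsilon)(K_Y+B^++tH)\sim_\Q K_Y+B^++\epsilon E+(\epsilon A+tH).
\qedhere
$$
\end{proof}

The counterexamples are wild quotients. Their discrepancies are computed in
\cite{Ya} for linear actions of $\Z/p$. We need only a crude bound, valid for
every finite group.

\begin{lem}\label{quotient}
Let a finite group $G_0$ act on a smooth Fano variety $X_0$. Let
$\tilde X=X_0\times\PP(\Bbbk[G_0]^{\oplus(t+1)})$, where $t=2|G_0|$. Then
$X=\tilde X/G_0$ is a $\Q$-factorial terminal Fano variety. If $E$ is a prime
divisor over $\tilde X$ and $\ord_E|_{\Bbbk(X)}=e\ord_{E'}$, then
$eA_X(E')\le A_{\tilde X}(E)$.
\end{lem}

\begin{proof}
Let ${\mathfrak d}\ge e-1$ be the exponent of the different at $E$, and let
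$G_E$ be the decomposition group. Some homogeneous coordinate $l_0$ of the
second factor does not vanish on the center of $E$. Choose a coordinate $l_i$ on
each of the other $t$ copies of $\Bbbk[G_0]$, and set $\phi_i=l_i/l_0$. Let
$1\ne g\in G_E$. The functions $g\phi_i-\phi_i$ are regular at the generic point
of the center. Their differentials are independent there, since the coordinate
$gl_i$ occurs only in the $i$-th one. Hence
$$
t\min_i\ord_E(g\phi_i-\phi_i)\le A_{\tilde X}(E).
$$
For a general linear combination $\phi$ of the $\phi_i$, the different divides
$\prod_{1\ne g\in G_E}(g\phi-\phi)$. So ${\mathfrak d}<\frac12A_{\tilde X}(E)$.

If $E\subset\tilde X$, this gives ${\mathfrak d}=0$. Thus $K_{\tilde X}$ is the
pullback of $K_X$, and $X$ is a $\Q$-factorial Fano variety. For every $E$ we
then have
$$
A_{\tilde X}(E)-1=e(A_X(E')-1)+{\mathfrak d},
$$
which implies the stated inequality. If $E$ is exceptional, then
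$A_{\tilde X}(E)\ge2$. So ${\mathfrak d}<A_{\tilde X}(E)-1$, and $A_X(E')>1$.
\end{proof}

\begin{thm}\label{invariants}
Let $G\subset{\rm GL}(V)$ be a group whose finitely generated subgroups are
finite, with $\Bbbk[V]^G\ne\Bbbk$. Then a truncation of $\Bbbk[V]^G$ is an
asymptotically saturated subalgebra of $\bigoplus_jH^0(X,jD)$, for some divisor
$D$ on a $\Q$-factorial terminal Fano variety $X$.
\end{thm}

\begin{proof}
Let $X_0=\PP(V)$, and let $s\ne0$ be an invariant form of degree $r>0$. Set
$\cL_j=s^{-j}\Bbbk[V]^G_{jr}$, and let $K'\subseteq\Bbbk(X_0)$ be the field
generated by all $\cL_j$. Call a prime divisor $E$ over $X_0$
{\em horizontal} if $\ord_E$ is trivial on $K'$. Define
$$
\cV=\{f\in\Bbbk(X_0);\ \ord_Ef>-A_{X_0}(E)\mbox{ for all horizontal }E\}.
$$
On a normal projective model of $\Bbbk(X_0)$ over $K'$, all but finitely many
prime divisors have $A_{X_0}=1$. So $\cV$ has finite dimension over $K'$. For a
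finite subgroup $G_0\subseteq G$, the elements of $\cV$ fixed by $G_0$ form a
$K'$-subspace. Choose $G_0$ for which its dimension is least. For each $g\in G$
the group $\langle G_0,g\rangle$ is finite, so it fixes the same subspace. Thus
every element of $\cV$ fixed by $G_0$ is fixed by $G$.

Let $X=\tilde X/G_0$ be as in Lemma~\ref{quotient}, and let $D$ be the divisor
whose pullback to $\tilde X$ is $(s=0)$. Then $\cL_j\subseteq H^0(X,jD)$. Suppose
that $f\in\Bbbk(X)$ satisfies the hypothesis of Definition~\ref{sat}. By
Lemma~\ref{quotient},
$$
\ord_Ef>\tfrac jih_i(E)-A_{\tilde X}(E)
$$
for all $E$ over $\tilde X$. For prime divisors on $\tilde X$, this gives
$\dv(f)+j(s=0)\ge0$. Hence $f\in s^{-j}\Bbbk[V]_{jr}\subset\Bbbk(X_0)$. For
pullbacks of horizontal divisors we have $h_i(E)=0$, so $f\in\cV$. As $f$ is
fixed by $G_0$, it is fixed by $G$. Therefore $f\in\cL_j$.
\end{proof}

\begin{proof}(of Theorem~\ref{main}(2))
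By Totaro's refinement of the examples of Nagata and Mukai (\cite{To}), over any
field there is a representation of ${\mathbb G}_a^3$ of dimension $18$ whose
ring of invariants is not finitely generated. No truncation of this graded
domain is finitely generated either. In characteristic $p$, the finitely
generated subgroups of $G={\mathbb G}_a^3(\Bbbk)$ are finite, so
Theorem~\ref{invariants} applies.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[Am]{Am} F. Ambro, {\em Asymptotically saturated toric algebras},
arXiv:math/0507350.

\bibitem[Be]{Be} V. Berkovich, {\em Spectral theory and analytic geometry over
non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem[Bi]{Bi} C. Birkar, {\em Existence of flips and minimal models for
3-folds in char $p$}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan,
{\em Existence of minimal models for varieties of log general type},
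J. Amer. Math. Soc. 23 (2010).

\bibitem[BC]{BC} S. Boucksom, H. Chen, {\em Okounkov bodies of filtered linear
series}, Compos. Math. 147 (2011).

\bibitem[Ca]{Ca} E. Canton, {\em Berkovich log discrepancies in positive
characteristic}, Pure Appl. Math. Q. 16 (2020).

\bibitem[CT]{CT} P. Cascini, H. Tanaka, {\em Relative semi-ampleness in positive
characteristic}, arXiv:1706.04845.

\bibitem[dJ]{dJ} A. J. de Jong, {\em Smoothness, semi-stability and
alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[HM]{HM} C. Hacon, J. McKernan, {\em On the existence of flips},
arXiv:math/0507597.

\bibitem[HW]{HW} C. Hacon, J. Witaszek, {\em The minimal model program for
threefolds in characteristic five}, Duke Math. J. 171 (2022).

\bibitem[HX]{HX} C. Hacon, C. Xu, {\em On the three dimensional minimal model
program in positive characteristic}, J. Amer. Math. Soc. 28 (2015).

\bibitem[KK]{KK} K. Kaveh, A. Khovanskii, {\em Newton--Okounkov bodies,
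semigroups of integral points, graded algebras and intersection theory},
Ann. of Math. 176 (2012).

\bibitem[Ke]{Ke} S. Keel, {\em Basepoint freeness for nef and big line bundles
in positive characteristic}, Ann. of Math. 149 (1999).

\bibitem[Ko]{Ko} J. Koll\'ar, {\em Quotients by finite equivalence relations},
arXiv:0812.3608.

\bibitem[KM]{KM} J. Koll\'ar, S. Mori, {\em Birational geometry of algebraic
varieties}, Cambridge Univ. Press, 1998.

\bibitem[Li]{Li} C. Li, {\em Minimizing normalized volumes of valuations},
Math. Z. 289 (2018).

\bibitem[LX]{LX} Y. Liu, C. Xu, {\em K-stability of cubic threefolds},
Duke Math. J. 168 (2019).

\bibitem[Mu]{Mu} M. Musta\c t\u a, {\em The non-nef locus in positive
characteristic}, in: A celebration of algebraic geometry, Clay Math. Proc. 18
(2013).

\bibitem[Sh]{Sh} V. V. Shokurov, {\em Prelimiting flips},
Tr. Mat. Inst. Steklova 240 (2003), 82--219.

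\bibitem[Te]{Te} M. Temkin, {\em Metrization of differential pluriforms on
Berkovich analytic spaces}, in: Nonarchimedean and tropical geometry, Springer,
2016.

\bibitem[To]{To} B. Totaro, {\em Hilbert's fourteenth problem over finite
fields, and a conjecture on the cone of curves}, arXiv:0808.0695.

\bibitem[XZ]{XZ} C. Xu, Z. Zhuang, {\em Uniqueness of the minimizer of the
normalized volume function}, Camb. J. Math. 9 (2021).

\bibitem[Ya]{Ya} T. Yasuda, {\em Discrepancies of $p$-cyclic quotient
varieties}, J. Math. Sci. Univ. Tokyo 26 (2019).

\end{thebibliography}

\end{document}
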